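\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}

\title{Euclidean orders and upper bounds for levels in arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

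\begin{document}

\begin{abstract}
A conjecture of Eckhoff, Linhart, and Welzl predicts that, among simple arrangements of $n$ hemispheres in $S^d$, the neighborly ones have the most faces of any given dimension and of level at most $k$.
We prove that neighborly arrangements maximize the sum of every convex function of the level, for all $n$, all $d$, and every face dimension.
In particular, the conjectured inequalities always hold once they are summed over $k$.
We also prove the conjecture itself for faces of all dimensions when $n>(d+2)k$, and for all $n$ when the faces have dimension at least $2k-1$. The other cases are not settled here.
The proofs order the chambers by their distance from a generic point. This yields a resolution on a product of two projective spaces, whose cohomology splits according to the level.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=(v_1,\dots,v_n)$ be a configuration of vectors in general position in $\R^{d+1}$.
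The hemispheres $\{\langle v_i,\cdot\rangle\geq 0\}$ cut the sphere $S^d$ into faces, and the \emph{level} of a face is the number of hemispheres that do not contain it.
Write $f_{s,\ell}(V)$ for the number of faces of codimension $s$ and level $\ell$, and set $f_{s,\leq k}=f_{s,0}+\dots+f_{s,k}$.
When $V$ comes from a set of $n$ points in $\R^d$, the vertices of level $k$ are its $k$-facets and the chambers of level $k$ are its $k$-sets.

By McMullen's Upper Bound Theorem \cite{McM}, the numbers $f_{s,0}$ are largest for neighborly configurations.
Eckhoff \cite{Eck}, Linhart \cite{Lin}, and Welzl \cite{Wel} proposed an extension to higher levels, which we quote in the form given in \cite{SW1}.

\begin{conjecture}[Eckhoff--Linhart--Welzl]
Let $V$ and $W$ be configurations of $n$ vectors in general position in $\R^{d+1}$, with $W$ neighborly. Then
\begin{equation}\label{eq:ELW}
f_{s,\leq k}(V)\leq f_{s,\leq k}(W)
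\end{equation}
for $0\leq s\leq d$ and $0\leq k\leq (n-d-2)/2$.
\end{conjecture}

Random sampling gives \eqref{eq:ELW} up to a factor that depends on $d$ \cite{CS}.
For vertices, the exact inequality was obtained in \cite{Peck,AG} (for $d\leq 2$) and in \cite{Wel} (for point sets in $\R^3$), and its analogue for halfspaces in \cite{Lin} (for $d\leq 4$).
Wagner \cite{Wag} proved the vertex bound in every dimension up to a factor of $4$, or $2$ for halfspaces.
Streltsova and Wagner \cite{SW1} settled the case $n=d+4$ by means of an invariant that they call the $g$-matrix.
The conjecture has recently been linked to crossing numbers of simplicial complexes \cite{HNS}.

In this work we obtain sharp inequalities that hold in every dimension and for faces of every dimension.
The main one has no restriction on the parameters. Here $f_V(x,y)=\sum f_{s,\ell}(V)\,x^sy^\ell$.

\begin{customthm}{\ref{thm:convex}}
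Let $V$ and $W$ be configurations of $n\geq d+2$ vectors in general position in $\R^{d+1}$, with $W$ neighborly.
Then $(f_W-f_V)/(1-y)^2$ is a polynomial with nonnegative coefficients.
Consequently, for every $s$ and every convex function $\varphi\colon\R\to\R$,
\[ \sum_\ell\varphi(\ell)\,f_{s,\ell}(V)\leq\sum_\ell\varphi(\ell)\,f_{s,\ell}(W). \]
\end{customthm}

The coefficient of $x^sy^k$ in this polynomial is the sum of the differences between the two sides of \eqref{eq:ELW}, over the levels $0,\dots,k$. So the conjecture always holds in summed form.

Our method comes from the work of Lofano and Paolini on the minimality of arrangement complements \cite{LP}.
They sort the chambers of an affine arrangement by their Euclidean distance from a generic point. They then show that the way a chamber is attached to its predecessors is governed by one face, namely the face that contains its nearest point.
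We apply this order to a complex of line bundles in place of the Salvetti complex.
The usual approach to levels sweeps the arrangement with a linear function \cite{Mul,Wag}, and such a function need not attain a minimum on an unbounded face.
The distance from a point always does, and this matters because the faces of low level need not lie in a common hemisphere.

In Section \ref{sec:decomposition} we recall the resulting decomposition of the set of faces.
In Section \ref{sec:resolution} we use it to resolve an ideal sheaf on $\PP^j\times\PP^{d-j}$ that does not depend on the arrangement.
Cellular resolutions built from arrangements go back to Novik, Postnikov, and Sturmfels \cite{NPS}.
The idea of extracting inequalities from line bundles on products of projective spaces is borrowed from Eisenbud and Schreyer \cite{ES}.

In Section \ref{sec:bounds} we show that, after a suitable twist, the faces of low level contribute a direct summand of the cohomology.
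The dimension of this summand is one of the $h$-numbers defined in Section \ref{sec:h}, and this gives the following bounds.

\begin{customthm}{\ref{thm:affine}}
Let $\A$ be a simple arrangement of $n$ halfspaces in $\R^d$. For $0\leq j\leq d$ and $0\leq k\leq n-d-1$,
\[ 0\leq h_{j,k}(\A)\leq\binom{n-d-1-k+j}{j}\binom{k+d-j}{d-j}. \]
\end{customthm}

In Section \ref{sec:sphere} we pass to the sphere.
It was conjectured in \cite{SW1} that the first quadrant of the $g$-matrix is nonnegative. We prove that its partial sums along the first index are nonnegative (Theorem \ref{thm:g}), and Theorem \ref{thm:convex} follows by Gale duality.

Section \ref{sec:sublevels} deals with the inequality \eqref{eq:ELW} itself.

\begin{customthm}{\ref{thm:ELW}}
The Eckhoff--Linhart--Welzl conjecture holds in each of the following cases:
\begin{enumerate}
\item[(i)] $s+2k\leq d+1$;
\item[(ii)] $n>(d+2)k$;
\item[(iii)] $n>(d+1)k+1$, and $V$ comes from a point set in $\R^d$.
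\end{enumerate}
\end{customthm}

Thus, for given $d$ and $k$, the conjecture is true for all but finitely many $n$.
We do not prove it in full. The remaining range is discussed in Remark \ref{rmk:open}.

\section{Background and notations}

This section collects what we need about levels, Gale duality, and line bundles.
For an integer $m\geq0$ we regard $\binom{z}{m}$ as a polynomial in $z$, and we put $\binom zm=0$ for $m<0$.

\subsection{Arrangements and levels}

We write $[n]=\{1,\dots,n\}$.
An \emph{arrangement of halfspaces} $\A$ in $\R^d$, with $d\geq1$, is given by affine functions $a_1,\dots,a_n$, where $n>d$.
It is \emph{simple} if any $d$ of the gradients $\nabla a_i$ are linearly independent and no $d+1$ of the functions have a common zero.
For $B\subseteq[n]$ with $|B|\leq d$, the common zeros of the $a_i$ with $i\in B$ then form a \emph{flat} $X_B$ of codimension $|B|$.

Faces are taken to be closed, and those of codimension $0$ are the \emph{chambers}.
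A face $F$ is identified with the vector of the signs $F_i$ taken by the $a_i$ on its relative interior. This splits $[n]$ into three sets $F_+$, $F_0$, $F_-$.
The codimension of $F$ is $c(F)=|F_0|$, and its level is $\ell(F)=|F_-|$.
In a simple arrangement, the faces containing $F$ are obtained by replacing zeros of $F$ with arbitrary signs.
We set
\[ f_\A(x,y)=\sum_F x^{c(F)}y^{\ell(F)}. \]

A \emph{configuration} $V$ of $n\geq d+2$ vectors in $\R^{d+1}$ is always assumed to be in general position: any $d+1$ of the vectors are linearly independent.
The same notation applies to its faces, which are cut out on $S^d$ by the functions $\langle v_i,\cdot\rangle$.
We call $V$ \emph{pointed} if it has a chamber of level $0$. The pointed configurations are those that come from point sets in $\R^d$.

\subsection{Gale duality and the $g$-matrix}

Our reference is \cite{SW2}. Put $r=d+1$.
A \emph{Gale dual} $V^*$ of $V$ is a configuration of $n$ vectors in $\R^{n-r}$ such that the row spaces of the matrices $V$ and $V^*$ are orthogonal complements.
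A configuration is \emph{coneighborly} if it has no face of level at most $(n-d-2)/2$.
It is \emph{neighborly} if its Gale dual is coneighborly, that is, if $V^*$ has no face of level at most $d/2$.
An example is given by the vertices of a cyclic polytope.

\begin{theorem}[\cite{SW2}]\label{thm:SW}
Let $V$ and $W$ be configurations of $n$ vectors in $\R^r$. Then
\begin{equation}\label{eq:gale}
f_V(x,y)=(x+y+1)^n-(-1)^{n-r}x^n-(x+1)^nf_{V^*}\!\left(\frac{-x}{x+1},\frac{x+y}{x+1}\right).
\end{equation}
Moreover, there are integers $g_{j,k}=g_{j,k}(V\to W)$, for $0\leq j\leq r$ and $0\leq k\leq n-r$, such that $g_{j,k}=-g_{r-j,k}=-g_{j,n-r-k}$ and
\begin{align}
f_W-f_V&=\sum_{j,k}g_{j,k}\,(x+y)^j(x+1)^{r-j}y^k,\label{eq:fg}\\
f_{V^*}-f_{W^*}&=\sum_{j,k}g_{j,k}\,(x+y)^k(x+1)^{n-r-k}y^j.\label{eq:fgdual}
\end{align}
\end{theorem}

The integers $g_{j,k}(V\to W)$ form the \emph{$g$-matrix} of the pair.

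\subsection{The $h$-numbers}\label{sec:h}

Let $f(x,y)$ be a polynomial of degree at most $d$ in $x$.
The difference between $x+1$ and $x+y$ is invertible in $\Z[[y]]$, so there is a unique expansion
\begin{equation}\label{eq:hdef}
\frac{f(x,y)}{1-y}=\sum_{j=0}^d\sum_{k\geq0}h_{j,k}\,(x+y)^j(x+1)^{d-j}y^k.
\end{equation}
The substitution $t=(x+y)/(x+1)$, for which $x+1=(1-y)/(1-t)$, turns it into
\begin{equation}\label{eq:hseries}
h(t,y)=\sum_{j,k}h_{j,k}\,t^jy^k=\frac{(1-t)^d}{(1-y)^{d+1}}\,f\!\left(\frac{t-y}{1-t},y\right).
\end{equation}
For $f=f_\A$ or $f=f_V$ we obtain the \emph{$h$-numbers} $h_{j,k}(\A)$ and $h_{j,k}(V)$.
They play the role of the partial sums, over the level, of Mulmuley's $h$-matrix \cite{Mul}.
The following properties can be read off from \eqref{eq:hdef} and \eqref{eq:hseries}.
\begin{enumerate}
\item[(H1)] The number $h_{j,k}$ depends only on the faces of level at most $k$, and it vanishes if there are none.
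\item[(H2)] The number $f_{s,\leq k}$ is a linear combination of the $h_{j,k'}$ with $k'\leq k$. The coefficients are nonnegative and do not depend on the arrangement.
\item[(H3)] If $f=\sum g_{j,k}(x+y)^j(x+1)^{d+1-j}y^k$, then $h_{j,k}=\sum_{i\leq j}g_{i,k}$.
\end{enumerate}

\subsection{Line bundles}\label{sec:bundles}

Let $X=\PP^a\times\PP^b$ over $\mathbb C$, with $a,b\geq 0$.
The line bundle $\OO(p,q)$ has Euler characteristic $\binom{p+a}{a}\binom{q+b}{b}$.
It has no cohomology in positive degrees if $p\geq-a$ and $q\geq-b$.
It has no cohomology at all if $-a\leq p\leq-1$ or $-b\leq q\leq-1$.
These facts follow from \cite[Theorem III.5.1]{Har} and the K\"unneth formula.

\section{Decomposition of the set of faces}\label{sec:decomposition}

Until the end of Section \ref{sec:bounds}, $\A$ is a simple arrangement of $n$ halfspaces in $\R^d$.
Following \cite[Section 5]{LP}, call a point $x_0\in\R^d$ \emph{generic} if its distances from the flats $X_B$ are pairwise different.
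Generic points exist, because the squared distances from different flats are different polynomials. We fix one.

Let $p_B$ be the point of $X_B$ nearest to $x_0$, and write
\[ p_B-x_0=\sum_{i\in B}\mu_{B,i}\nabla a_i. \]
No coefficient $\mu_{B,i}$ is zero, since otherwise $p_B=p_{B\setminus\{i\}}$.
Similarly $a_i(p_B)\neq0$ for $i\notin B$, since otherwise $p_B=p_{B\cup\{i\}}$.

\begin{definition}
Let $C_B$ be the chamber whose $i$-th sign is the sign of $\mu_{B,i}$ for $i\in B$, and the sign of $a_i(p_B)$ for $i\notin B$.
Let $N(B)$ be the set of the $2^{|B|}$ faces obtained from $C_B$ by changing some of the signs indexed by $B$ to zero.
The \emph{Euclidean order} lists the sets $B$ as $B_1,B_2,\dots$, by increasing distance of $p_B$ from $x_0$.
\end{definition}

The next lemma is the form that the validity of Euclidean orders \cite[Section 5]{LP} takes for a simple arrangement. The proof is short in this case, so we include it.

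\begin{lemma}\label{lem:euclid}
The sets $N(B)$ form a partition of the set of faces, with the following properties.
\begin{enumerate}
\item[(i)] If $F\in N(B_m)$ and $G\supseteq F$, then $G\in N(B_{m'})$ for some $m'\leq m$.
\item[(ii)] If $m'<m$, then $C_{B_{m'}}$ and $C_{B_m}$ have opposite signs at some $i\in B_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be a point of a face $F$, and let $B=\{i\mid a_i(p)=0\}$.
In a neighborhood of $p$, the face $F$ is defined by $a_i=0$ for $i\in F_0$ and by $F_ia_i\geq0$ for $i\in B\setminus F_0$.
By convexity, $p$ is the point of $F$ nearest to $x_0$ if and only if $p-x_0=\sum_{i\in B}\mu_i\nabla a_i$ with $F_i\mu_i\geq0$ for all $i\in B\setminus F_0$.
This says that $p=p_B$ and $F\in N(B)$.
Hence $N(B)$ consists of the faces whose nearest point is $p_B$, and these sets form a partition.

Part (i) holds because a larger face is at least as close to $x_0$.
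For (ii), consider the cone of the points that lie on the same closed side as $C_{B_m}$ of every hyperplane indexed by $B_m$.
By the same criterion, its nearest point is $p_{B_m}$.
The chamber $C_{B_{m'}}$ is strictly closer to $x_0$, so it is not contained in this cone.
\end{proof}

Let $\ell(B)$ be the level of the point $p_B$, and let $\iota(B)$ be the number of negative coefficients $\mu_{B,i}$.
The faces in $N(B)$ contribute $y^{\ell(B)}(x+y)^{\iota(B)}(x+1)^{|B|-\iota(B)}$ to $f_\A$. So \eqref{eq:hseries} gives the following formula.

\begin{corollary}\label{cor:euclid}
The $h$-numbers of $\A$ have generating function
\[ h(t,y)=\sum_{|B|\leq d}t^{\iota(B)}y^{\ell(B)}\,\frac{(1-t)^{d-|B|}}{(1-y)^{d-|B|+1}}. \]
\end{corollary}

\begin{example}
Take three halfplanes whose intersection is an equilateral triangle, and take $x_0$ near its center.
All seven points $p_B$ have level $0$, and $\iota(B)=|B|$. Therefore
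\[ h(t,0)=(1-t)^2+3t(1-t)+3t^2=1+t+t^2. \]
\end{example}

As the example shows, flats of positive dimension contribute terms of both signs.
To control these cancellations, we are going to realize the $h$-numbers as dimensions of cohomology groups.

\section{Construction of the resolution}\label{sec:resolution}

Let $X=\PP^a\times\PP^b$.
Choose sections $\lambda_1,\dots,\lambda_n$ of $\OO(1,0)$, any $a+1$ or fewer of which are linearly independent.
Likewise choose sections $\lambda'_1,\dots,\lambda'_n$ of $\OO(0,1)$, any $b+1$ or fewer of which are linearly independent.
At any point of $X$, those among the $2n$ sections that vanish are part of a regular system of parameters. In particular, there are at most $a+b$ of them.
Consider the product of ideal sheaves
\[ \I_n=\prod_{i=1}^n(\lambda_i,\lambda'_i)\subseteq\OO_X. \]
We first study its cohomology, which has nothing to do with $\A$.

\begin{lemma}\label{lem:vanishing}
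Let $n,a,b\geq0$, and let $p,q$ be integers.
\begin{enumerate}
\item[(i)] If $p+q\geq n-1$, $p\geq\min(b-1,n-a)$, and $q\geq\min(a-1,n-b)$, then $H^i(X,\I_n(p,q))=0$ for all $i>0$.
\item[(ii)] If $p+q=n-1$, then $\chi(\I_n(p,q))=\binom{p-b+a}{a}\binom{q-a+b}{b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $n\geq1$. Let $X'\cong\PP^{a-1}\times\PP^b$ be the zero locus of $\lambda_n$, which is empty if $a=0$. Let $\I'_{n-1}$ be the image of $\I_{n-1}$ in $\OO_{X'}$.
The restricted sections satisfy the same independence conditions on $X'$.
We claim that there is an exact sequence
\begin{equation}\label{eq:restriction}
0\to\I_{n-1}(p-1,q)\xrightarrow{\ \lambda_n\ }\I_n(p,q)\to\I'_{n-1}(p,q-1)\to0.
\end{equation}
This is clear away from $X'$.
At a point of $X'$, the ideal $\I_{n-1}$ is generated by monomials in local parameters other than $\lambda_n$, so $\lambda_n$ is a nonzerodivisor modulo $\I_{n-1}$.
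Multiplication by $\lambda'_n$ maps $\I_{n-1}$ onto $\I_n/\lambda_n\I_{n-1}$, and its kernel is therefore $\I_{n-1}\cap(\lambda_n)$. This proves the claim.

We prove (i) by induction on $n$.
For $n=0$, either $X$ is a point or the hypotheses give $p\geq-a$ and $q\geq-b$.
Let $n\geq1$. If $p\geq\min(b,n-a)$, then both outer terms of \eqref{eq:restriction} satisfy the hypotheses, with $a-1$ in place of $a$ for the last one, and we are done.
If $q\geq\min(a,n-b)$, we exchange the roles of the two factors.
If neither holds, the hypotheses force $p=b-1<n-a$ and $q=a-1$. Then $p+q=a+b-2<n-1$, which is excluded.

For (ii), the claimed formula satisfies the recursion given by \eqref{eq:restriction}, by Pascal's rule applied to the first binomial coefficient.
For $n=0$ we have $q=-1-p$. Then both the formula and $\chi(\OO(p,q))$ are equal to
\[ (-1)^b\,\frac{(p+a)(p+a-1)\cdots(p-b+1)}{a!\,b!}.\qedhere \]
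\end{proof}

From now on we assume that $a+b=d$. To a face $F$ of $\A$ we attach the section
\[ m_F=\prod_{i\notin F_-}\lambda_i\prod_{i\notin F_+}\lambda'_i \]
and the invertible ideal sheaf $\LL_F\subseteq\OO_X$ that it generates.
If $G\supseteq F$, then $m_G$ divides $m_F$, so there is an inclusion $\LL_F\subseteq\LL_G$.

\begin{definition}
Let $\K$ be the complex with terms $\K_c=\bigoplus_{c(F)=c}\LL_F$ and with the following differential.
For $i\in F_0$, let $e_i^{\pm}$ be the inclusion of $\LL_F$ into the summand of the face obtained by changing $F_i$ to $\pm$. On $\LL_F$ we set
\[ \partial=\sum_{i\in F_0}(-1)^{|\{i'\in F_0\,\mid\,i'<i\}|}\,(e_i^+-e_i^-). \]
\end{definition}

The signs are those of a cubical chain complex, so $\partial^2=0$.
The sum of the inclusions defines a map $\K_0\to\OO_X$ that vanishes on $\partial\K_1$.

\begin{theorem}\label{thm:resolution}
The complex $\K$ is a resolution of $\I_n$.
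\end{theorem}

\begin{proof}
Let $\K^{(m)}$ be the sum of the $\LL_F$ with $F\in N(B_1)\cup\dots\cup N(B_m)$. It is a subcomplex by Lemma \ref{lem:euclid}(i).
Let $\I^{(m)}$ be the ideal sheaf generated by the sections of the chambers $C_{B_1},\dots,C_{B_m}$.
We show by induction on $m$ that $\K^{(m)}$ resolves $\I^{(m)}$. For $m=0$ both are zero.

Write $B=B_m$ and $C=C_B$.
For $i\in B$, put $\phi_i=\lambda'_i$ if $C_i=+$, and $\phi_i=\lambda_i$ if $C_i=-$.
Changing the $i$-th sign of a face of $N(B)$ to zero multiplies its section by $\phi_i$.
So the quotient $\K^{(m)}/\K^{(m-1)}$ is, up to signs, the Koszul complex of the sections $\phi_i$, tensored with $\LL_C$.
Their common zero locus $Y$ is either empty or a product of two linear subspaces, and at its points the $\phi_i$ form a regular sequence.
Hence the quotient has homology only in degree $0$, where it equals $\LL_C\otimes\OO_Y$.

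By the long exact sequence and the induction hypothesis, $\K^{(m)}$ has no homology in positive degrees, and we have an exact sequence
\[ 0\to\I^{(m-1)}\to H_0(\K^{(m)})\to\LL_C\otimes\OO_Y\to0. \]
It remains to check that the induced surjection $\LL_C\otimes\OO_Y\to\I^{(m)}/\I^{(m-1)}$ is injective.
We may assume that $Y$ is not empty.
By Lemma \ref{lem:euclid}(ii), the section of every earlier chamber is divisible by some $\phi_i$. So $\I^{(m-1)}$ is contained in the ideal of $Y$.
On the other hand, no factor of $m_C$ is one of the $\phi_i$. By linear independence, no such factor vanishes identically on $Y$.
As $Y$ is integral, a local function $\psi$ with $\psi\, m_C\in\I^{(m-1)}$ must vanish on $Y$.
This completes the induction.

Thus $\K$ resolves the ideal generated by the sections $m_C$ of all the chambers.
At a given point of $X$, there are at most $d$ indices $i$ for which $\lambda_i$ or $\lambda'_i$ vanishes.
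Since $\A$ is simple, the chambers realize every sign pattern on these indices.
So this ideal has the same stalks as $\I_n$.
\end{proof}

\begin{remark}
In the language of \cite{HT}, Lemma \ref{lem:euclid} says that the monomials $m_C$ have linear quotients in the Euclidean order, and $\K$ is an iterated mapping cone.
A closely related fact is the shellability of the polar complex of a generic arrangement, proved by Itskov, Kunin, and Rosen \cite{IKR}.
\end{remark}

\section{Bounds on the $h$-numbers}\label{sec:bounds}

We begin by computing the contribution of a single face to an $h$-number.

\begin{lemma}\label{lem:formula}
For $0\leq j\leq d$ and $k\geq0$,
\[ h_{j,k}(\A)=\sum_{\ell(F)+c(F)\,\leq\,k+j}(-1)^{c(F)+j}\binom{k+j-\ell(F)}{j}\binom{k+d-\ell(F)-c(F)}{d-j}. \]
\end{lemma}

\begin{proof}
By \eqref{eq:hseries}, a face of codimension $c$ and level $\ell$ contributes to $h(t,y)$ the series
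\[ y^\ell\,\frac{(t-y)^c(1-t)^{d-c}}{(1-y)^{d+1}}=y^\ell\sum_{i=0}^c(-1)^i\binom ci\frac{(1-t)^{d-c+i}}{(1-y)^{d-c+i+1}}, \]
where we used $t-y=(1-y)-(1-t)$.
Put $e=k-\ell$. The coefficient of $t^jy^k$ is zero for $e<0$.
For $e\geq0$, we use $\binom Mj\binom{e+M}{e}=\binom{e+j}{j}\binom{e+M}{e+j}$ with $M=d-c+i$, and find that the coefficient is
\[ (-1)^j\binom{e+j}{j}\sum_{i=0}^c(-1)^i\binom ci\binom{e+d-c+i}{e+j}=(-1)^{c+j}\binom{e+j}{j}\binom{e+d-c}{d-j}. \]
This proves the formula with the sum running over the faces with $\ell\leq k$.

The two ranges of summation differ only by vanishing terms.
If $\ell>k$ and $\ell+c\leq k+j$, then $0\leq k+j-\ell<j$.
If $\ell\leq k$ and $\ell+c>k+j$, then $0\leq k+d-\ell-c<d-j$.
\end{proof}

\begin{theorem}\label{thm:affine}
Let $\A$ be a simple arrangement of $n$ halfspaces in $\R^d$. For $0\leq j\leq d$ and $0\leq k\leq n-d-1$,
\[ 0\leq h_{j,k}(\A)\leq\binom{n-d-1-k+j}{j}\binom{k+d-j}{d-j}. \]
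\end{theorem}

\begin{proof}
Take $a=j$, $b=d-j$, $q=k+j$, and $p=n-1-q$.
Then $p\geq b$ and $q\geq a$, so Lemma \ref{lem:vanishing} applies.
By Theorem \ref{thm:resolution}, the hypercohomology of $\K(p,q)$ is the cohomology of $\I_n(p,q)$.
It is therefore concentrated in degree $0$, and its dimension is the upper bound in the statement.

For a face $F$ of codimension $c$ and level $\ell$, we have
\[ \LL_F(p,q)\cong\OO(\ell-q-1,\;q-\ell-c). \]
Call $F$ \emph{low} if $\ell+c\leq q$, and \emph{high} if $\ell>q$. No face is both.
When we pass to a larger face, $\ell+c$ does not increase and $\ell$ does not decrease.
So the low faces and the high faces span two subcomplexes $\K^{\mathrm{low}}$ and $\K^{\mathrm{high}}$ of $\K(p,q)$.

Suppose that $F$ is neither low nor high.
Then the two degrees of $\LL_F(p,q)$ are negative, and their sum is $-1-c\geq-1-a-b$.
Hence the first lies in $[-a,-1]$ or the second lies in $[-b,-1]$.
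By Section \ref{sec:bundles}, this line bundle has no cohomology.
It follows that the quotient of $\K(p,q)$ by $\K^{\mathrm{low}}\oplus\K^{\mathrm{high}}$ has no hypercohomology, and so
\[ \HH^i(\K^{\mathrm{low}})\oplus\HH^i(\K^{\mathrm{high}})\cong H^i(X,\I_n(p,q))\qquad\text{for all }i\in\Z. \]
In particular, $\HH^i(\K^{\mathrm{low}})=0$ for $i\neq0$, and
\[ 0\leq\chi(\K^{\mathrm{low}})\leq\dim H^0(X,\I_n(p,q)). \]

Finally, a low face contributes to $\chi(\K^{\mathrm{low}})$ the number
\[ (-1)^c\binom{\ell-q-1+j}{j}\binom{q-\ell-c+d-j}{d-j}=(-1)^{c+j}\binom{k+j-\ell}{j}\binom{k+d-\ell-c}{d-j}. \]
By Lemma \ref{lem:formula}, we conclude that $\chi(\K^{\mathrm{low}})=h_{j,k}(\A)$.
\end{proof}

\section{Arrangements of hemispheres}\label{sec:sphere}

Let $V$ be a configuration of $n\geq d+2$ vectors in $\R^{d+1}$, and suppose for the moment that $d\geq1$.
Choose a vector $u$ such that $v_1,\dots,v_n,u$ are in general position.
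The functions $\langle v_i,\cdot\rangle$ define a simple arrangement of halfspaces $\A_u$ in the affine space $\{\langle u,\cdot\rangle=1\}$.

\begin{proposition}\label{prop:charts}
We have $h_{j,k}(V)=h_{j,k}(\A_u)+h_{d-j,k}(\A_{-u})$.
In particular, $h_{j,k}(V)=h_{d-j,k}(V)$, and $h_{j,k}(V)\geq0$ for $k\leq n-d-1$.
\end{proposition}

\begin{proof}
Every face of $V$ is a spherical polytope, and no vertex is orthogonal to $u$.
So a face either meets the open hemisphere $\{\langle u,\cdot\rangle>0\}$ or is contained in the opposite open hemisphere.
The faces of the first kind correspond to the faces of $\A_u$, and those of the second kind to the bounded faces of $\A_{-u}$.
Thus $f_V=f_{\A_u}+f^{\mathrm b}_{\A_{-u}}$, where $f^{\mathrm b}$ counts bounded faces only.

In a simple arrangement $\A$, the faces containing a given face $F$ contribute $(x+y+1)^{c(F)}y^{\ell(F)}$ to $f_\A$. Therefore
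\[ f_\A(-x-y-1,y)=\sum_Gx^{c(G)}y^{\ell(G)}\sum_{F\subseteq G}(-1)^{c(F)}=(-1)^df^{\mathrm b}_\A(x,y). \]
The last step is Euler's relation: for a polyhedron $G$ with a vertex, the sum of $(-1)^{\dim F}$ over its nonempty faces is $1$ if $G$ is bounded and $0$ otherwise.
The substitution $x\mapsto-x-y-1$ sends $x+y$ to $-(x+1)$ and $x+1$ to $-(x+y)$.
By \eqref{eq:hdef}, the $h$-numbers of $f^{\mathrm b}_\A$ are thus the numbers $h_{d-j,k}(\A)$.

This proves the formula. The symmetry follows by exchanging $u$ and $-u$, and the inequality follows from Theorem \ref{thm:affine}.
\end{proof}

The last two assertions also hold for $d=0$, because $h_{0,k}(V)$ is then the number of points of $S^0$ of level at most $k$.

\begin{theorem}\label{thm:g}
Let $U$, $V$, $W$ be configurations of $n\geq d+2$ vectors in $\R^{d+1}$, with $U$ coneighborly and $W$ neighborly. Then
\begin{align*}
\sum_{i\leq j}g_{i,k}(U\to V)&\geq0&&\text{for }0\leq j\leq d\text{ and }0\leq k\leq(n-d-2)/2,\\
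\sum_{i\leq k}g_{j,i}(V\to W)&\geq0&&\text{for }0\leq j\leq d/2\text{ and }0\leq k\leq n-d-2.
\end{align*}
\end{theorem}

\begin{proof}
By \eqref{eq:fg} and (H3), the first sum equals $h_{j,k}(V)-h_{j,k}(U)$. In the given range, $h_{j,k}(U)=0$ by (H1).

The Gale duals define arrangements on a sphere of dimension $n-d-2$.
By \eqref{eq:fgdual} and (H3), the second sum equals $h_{k,j}(V^*)-h_{k,j}(W^*)$.
Here $h_{k,j}(W^*)=0$, since $W^*$ has no face of level at most $d/2$.

Both inequalities now follow from Proposition \ref{prop:charts}, applied to $V$ and to $V^*$.
\end{proof}

\begin{theorem}\label{thm:convex}
Let $V$ and $W$ be configurations of $n\geq d+2$ vectors in general position in $\R^{d+1}$, with $W$ neighborly.
Then $(f_W-f_V)/(1-y)^2$ is a polynomial with nonnegative coefficients.
Consequently, for every $s$ and every convex function $\varphi\colon\R\to\R$,
\[ \sum_\ell\varphi(\ell)\,f_{s,\ell}(V)\leq\sum_\ell\varphi(\ell)\,f_{s,\ell}(W). \]
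\end{theorem}

\begin{proof}
Put $r=d+1$ and $g_{j,k}=g_{j,k}(V\to W)$.
Since $g_{j,k}=-g_{j,n-r-k}$, the sum of $g_{j,k}$ over all $k$ is zero. So we can write
\[ \sum_kg_{j,k}\,y^k=(1-y)\,G_j(y), \]
where the coefficients of the polynomial $G_j$ are the sums $\sum_{i\leq k}g_{j,i}$ for $k\leq n-d-2$.
By Theorem \ref{thm:g}, they are nonnegative when $j\leq d/2$.

We now use $g_{j,k}=-g_{r-j,k}$ to pair the terms of \eqref{eq:fg}, and get
\begin{equation}\label{eq:difference}
\frac{f_W-f_V}{1-y}=\sum_{j\leq d/2}G_j(y)\,P_j(x,y),
\end{equation}
where
\begin{align*}
P_j&=(x+y)^j(x+1)^{r-j}-(x+y)^{r-j}(x+1)^j\\
&=(1-y)\sum_{i=j}^{d-j}(x+y)^i(x+1)^{d-i}.
\end{align*}
This proves the first assertion.

Let $c_{s,k}\geq0$ be the coefficient of $x^sy^k$ in $(f_W-f_V)/(1-y)^2$. Then
\[ \sum_\ell\varphi(\ell)\bigl(f_{s,\ell}(W)-f_{s,\ell}(V)\bigr)=\sum_kc_{s,k}\bigl(\varphi(k)-2\varphi(k+1)+\varphi(k+2)\bigr)\geq0.\qedhere \]
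\end{proof}

\begin{corollary}\label{cor:summed}
With the same hypotheses, for all $s$ and all $k\geq0$,
\[ \sum_{i=0}^kf_{s,\leq i}(V)\leq\sum_{i=0}^kf_{s,\leq i}(W). \]
Equality holds if $V$ is neighborly.
\end{corollary}

\begin{proof}
The difference between the two sides is the coefficient $c_{s,k}$. If $V$ is neighborly too, we can exchange $V$ and $W$.
\end{proof}

\section{The conjecture for sublevels}\label{sec:sublevels}

In this section we remove the summation from Corollary \ref{cor:summed} in two situations.
Throughout, $V$ and $W$ are configurations of $n\geq d+2$ vectors in $\R^{d+1}$, with $d\geq 1$ and $W$ neighborly.
The first situation is that of faces of large dimension.

\begin{proposition}\label{prop:large}
If $s+2k\leq d+1$, then $f_{s,\leq k}(V)\leq f_{s,\leq k}(W)$.
\end{proposition}

\begin{proof}
The difference between the two sides is the coefficient of $x^sy^k$ in \eqref{eq:difference}.
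So it suffices to show that $x^sy^i$ has a nonnegative coefficient in $P_j$, for $i\leq k$ and $j\leq d/2$.
Put $r=d+1$ and $i'=r-s-i$. The hypothesis gives $i'\geq i$, and the coefficient is
\[ \binom ji\binom{r-j}{i'}-\binom{r-j}{i}\binom{j}{i'}. \]
If $i'>j$, the second term vanishes.
Otherwise the claim holds because $\binom{r-j}{m}/\binom jm$ is increasing for $0\leq m\leq j$, as $r-j>j$.
\end{proof}

For the second situation, we need to know that neighborly configurations attain the upper bound of Theorem \ref{thm:affine}.

\begin{lemma}\label{lem:neighborly}
For $0\leq j\leq d/2$ and $0\leq k\leq n-d-1$,
\[ h_{j,k}(W)=\binom{n-d-1-k+j}{j}\binom{k+d-j}{d-j}. \]
\end{lemma}

\begin{proof}
Substitute \eqref{eq:gale} into \eqref{eq:hseries}, and regard each of the three terms as a power series in $t$ and $y$.
The term coming from $f_{W^*}$ is divisible by $t^{\lfloor d/2\rfloor+1}$, because $W$ is neighborly.
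The term coming from $x^n$ is divisible by $(t-y)^n$, and $j+k<n$.
Since $x+y+1=(1-ty)/(1-t)$, it follows that $h_{j,k}(W)$ is the coefficient of $t^jy^k$ in
\[ \Phi_{\alpha,\beta}=\frac{(1-ty)^{\alpha+\beta-1}}{(1-t)^\alpha(1-y)^\beta},\qquad\alpha=n-d,\quad\beta=d+1. \]

For all integers $\alpha$ and $\beta$, this coefficient is $\binom{\alpha-1-k+j}{j}\binom{\beta-1-j+k}{k}$.
This is the Pfaff--Saalsch\"utz identity, which can be checked as follows.
From $1-ty=(1-t)+t(1-y)$ we get $\Phi_{\alpha,\beta}=\Phi_{\alpha-1,\beta}+t\,\Phi_{\alpha,\beta-1}$, and the proposed coefficients obey the same recursion by Pascal's rule.
By induction on $j$, the difference between the two expressions does not depend on $\alpha$.
For $\alpha=1-\beta$, both are equal to $(-1)^j\binom{\beta-1}{j}\binom{\beta-1+k}{k}$.
\end{proof}

Let $\Omega_k\subseteq S^d$ be the union of the faces of $V$ of level at most $k$.
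It is the compact set of the points $z$ for which at most $k$ of the numbers $\langle v_i,z\rangle$ are negative.

\begin{proposition}\label{prop:hemisphere}
Let $k\leq n-d-1$. If $\Omega_k$ is contained in an open hemisphere, then $f_{s,\leq k}(V)\leq f_{s,\leq k}(W)$ for every $s$.
\end{proposition}

\begin{proof}
By compactness, we may assume that the center $u$ of the hemisphere is in general position with respect to $V$.
Then $V$ and $\A_u$ have the same faces of level at most $k$.
Let $k'\leq k$. By (H1), Theorem \ref{thm:affine}, and Lemma \ref{lem:neighborly},
\[ h_{j,k'}(V)=h_{j,k'}(\A_u)\leq h_{j,k'}(W)\qquad\text{for }j\leq d/2. \]
The symmetry in Proposition \ref{prop:charts} extends the inequality $h_{j,k'}(V)\leq h_{j,k'}(W)$ to all $j$. We conclude by (H2).
\end{proof}

\begin{lemma}\label{lem:caratheodory}
The set $\Omega_k$ is contained in an open hemisphere if $n>(d+2)k$, and also if $V$ is pointed and $n>(d+1)k+1$.
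\end{lemma}

\begin{proof}
Suppose that it is not, so that the origin lies in the convex hull of $\Omega_k$.
Choose $z_1,\dots,z_m\in\Omega_k$ with a positive linear dependence and with $m$ minimal.
Then $2\leq m\leq d+2$, and the $z_e$ span a subspace of dimension $m-1$.
By general position, at most $d+2-m$ of the vectors $v_i$ are orthogonal to this subspace.
Each of the other vectors is negative on some $z_e$. Hence
\[ n\leq mk+d+2-m. \]
For $k=0$ this contradicts $n\geq d+2$. For $k\geq1$ it gives $n\leq(d+2)k$, which proves the first claim.

Now let $V$ be pointed and $k\geq1$. If $m\leq d+1$, the same bound gives $n\leq(d+1)k+1$.
If $m=d+2$, the $z_e$ positively span $\R^{d+1}$. Take a vector $z$ on which all the $v_i$ are negative.
By Carath\'eodory's theorem, $z$ is a nonnegative combination of $d+1$ of the $z_e$.
Every $v_i$ is negative on one of these, so $n\leq(d+1)k$.
\end{proof}

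\begin{theorem}\label{thm:ELW}
The Eckhoff--Linhart--Welzl conjecture holds in each of the following cases:
\begin{enumerate}
\item[(i)] $s+2k\leq d+1$;
\item[(ii)] $n>(d+2)k$;
\item[(iii)] $n>(d+1)k+1$, and $V$ comes from a point set in $\R^d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Case (i) is Proposition \ref{prop:large}. Cases (ii) and (iii) follow from Proposition \ref{prop:hemisphere} and Lemma \ref{lem:caratheodory}.
\end{proof}

\begin{example}
Case (i) covers every admissible $k$ as soon as $n\leq2d+3-s$.
Case (ii) covers $k=1$ for every $n\geq d+4$.
For $n=d+4$ this recovers the theorem of Streltsova and Wagner, from which they deduce Hill's bound for drawings of complete graphs by spherical arcs \cite{SW1}.
\end{example}

\begin{remark}\label{rmk:open}
When $s+2k>d+1$ and $n\leq(d+2)k$, we obtain \eqref{eq:ELW} only in the summed form of Corollary \ref{cor:summed}, or under the hypothesis of Proposition \ref{prop:hemisphere} or of case (iii).
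We expect that a further idea is needed there.
Already for point sets in $\R^3$, the vertex inequality is equivalent to the Generalized Lower Bound Theorem for polytopes with four more vertices than their dimension \cite{Wel}, and our argument contains no Lefschetz-type statement.
By (H2), Proposition \ref{prop:charts}, and Lemma \ref{lem:neighborly}, the full conjecture would follow if the upper bound of Theorem \ref{thm:affine} held for the numbers $h_{j,k}(V)$ with $j\leq d/2$ and $k\leq(n-d-2)/2$.
\end{remark}

\end{document}
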